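\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\pr}{\mathbf{P}}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bs}{\boldsymbol{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\toi}{\to\infty}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Leb}{Leb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
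\newtheorem{example}[theorem]{Example}

\title{Extremal behavior of random sequential packing:\\ a proof of Feder's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Congruent balls arrive at random in $\R^d$, and a ball is kept if it
  overlaps none of those kept earlier. Scoring the retained balls by
  their arrival times yields a stationary marked point process, for
  which no explicit description is available when $d\ge2$.

  We prove that its scores are regularly varying with index $1/d$.
  More precisely, the intensity of the packing at time $u$ falls short
  of its saturation value by $K_du^{-1/d}$ up to a polynomially
  smaller error, where $0<K_d<\infty$. This is the law conjectured by
  Feder in 1980. We also prove, in integrated form, the logarithmic
  divergence of the pair correlation at contact predicted by Pomeau
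  and Swendsen. Finally, we identify the tail configuration, show that
  the latest arrivals in a growing window have a Poisson limit, and
  obtain a Fr\'echet law for the saturation time.

  The proofs compare the packings obtained from a single Poisson input
  as the diameter of the balls varies.

  \vspace{0.1cm}\noindent
  \textbf{Keywords:} extreme score; Feder's law; Poisson convergence;
  random sequential adsorption; records; tail configuration

  \noindent
  \textbf{MSC 2020:} Primary 60G70; Secondary 60D05; 60G55; 82C22
\end{abstract}

\section{Introduction}

A high score in a stationary marked point process is often accompanied
by a characteristic arrangement of the points around it. Basrak,
Molchanov and Planini\'c \cite{BMP} formalized this through the tail
configuration. They showed that, under conditions on the dependence,
it determines the Poisson cluster limit anticipated by Aldous
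\cite{Aldous}; see Chenavier and Robert \cite{CR} and Chenavier and
Otto \cite{CO} for related results. This theory takes regular
variation of the scores as its starting point. In the examples of
\cite{BMP} it can be checked by computation, because each score is an
explicit function of a few points of a Poisson process. Once the points
interact, the existence of a tail index and the presence or absence of
clusters become the difficult questions.

We answer them for random sequential packing, also called random
sequential adsorption or random parking. Balls of unit diameter arrive
according to a space-time Poisson process, and a ball is accepted
unless it overlaps one accepted earlier. The score of an accepted ball
is its arrival time. If $\rho(u)$ denotes the intensity of the balls
accepted by time $u$, then $\rho(\infty)-\rho(u)$ is, up to
normalization, the tail of the typical score. On the basis of
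simulations, Feder \cite{Feder} proposed the law
\begin{equation}\label{eq:feder}
  \rho(\infty)-\rho(u)\sim \mathrm{const}\cdot u^{-1/d}.
\end{equation}
Pomeau \cite{Pomeau} and Swendsen \cite{Swendsen} derived it from the
assumption that at late times the space available for new centres
consists of independent small holes, whose linear size has a density
with a finite positive limit at zero. The same assumption led them to a
logarithmic divergence of the pair correlation function at contact.
Relation \eqref{eq:feder} has since been a standard tool for
extrapolating saturation densities, see \cite{Evans,TTVV}. Numerical
studies of saturated packings and of the saturation time include
\cite{ZT,Ciesla}.

In dimension one, \eqref{eq:feder} follows from the exact solution of
R\'enyi \cite{Renyi}. In higher dimensions, Penrose \cite{Penrose}
established the jamming limit, Penrose and Yukich \cite{PY} proved
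limit theorems at finite time, and Schreiber, Penrose and Yukich
\cite{SPY} proved stabilization and a central limit theorem at
saturation. To the best of our knowledge, neither \eqref{eq:feder} nor
the value of its exponent has been proved for any $d\geq2$.

Our main result, Theorem~\ref{thm:main}, establishes \eqref{eq:feder}
in all dimensions, with a polynomial error and an integral formula for
the constant. It also gives the logarithmic law at contact in
integrated form. Theorem~\ref{thm:extremes} then describes the
surroundings of a late ball and the limit of the high scores in a large
window.

The difficulty is that a hole can be cut by a ball landing in another
hole at distance about one. The position of that ball is confined to a
small set, so the joint densities of late balls are singular, and
repeated cutting could conceivably produce too many small holes. We do
not estimate these densities. Instead, we construct the packings for
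all diameters $r\in[1,2]$ from the same input. A hole surviving until
time $u$ forces $r$ to lie within about $u^{-1/d}$ of the circumradius
of a few accepted centres. On the other hand, each accepted centre is a
record for a function that does not involve $r$. From this we deduce
that only $u^{o(1)}$ points in a bounded region are accepted by time
$u$ for any $r$ at all. Averaging over $r$ now gives the exponent
$1/d$, and it gains a further power of $u$ unless the hole is isolated
and close to a simplex. Dilations of a Poisson input were used for
another deconcentration estimate by Sznitman \cite{Sznitman}. The idea
of controlling late arrivals by local saturation events and a
percolation argument comes from \cite{SPY}.

Section~\ref{sec:def} constructs the packings, and
Section~\ref{sec:tail} defines the limiting objects and states the
results. Section~\ref{sec:local} describes the available set at late
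times. Section~\ref{sec:vary} contains the record argument and the
averaging over the diameter. The proofs of the two theorems are
completed in Section~\ref{sec:proof}. We close this introduction with
the solvable case.

\begin{example}\label{ex:one}
  Let $d=1$. Then
  \[
    \rho'(u)=\exp\Big\{-2\int_0^u\frac{1-e^{-v}}{v}\,\dx v\Big\}
    \sim e^{-2\gamma_E}u^{-2},
  \]
  where $\gamma_E$ is Euler's constant. Consecutive centres at distance
  $2+2w$, $w>0$, have intensity $2u^2\rho'(u)e^{-2uw}\,\dx w$ at time
  $u$, see \cite{Renyi,TTVV}. Such a pair leaves a hole of length $2w$
  and shields it from everything outside. It is this shielding that
  fails for $d\geq2$.
\end{example}

\section{Sequential packing as a marked point process}\label{sec:def}

\subsection{Basic definitions}

Let $d\geq2$, and let $P$ be a Poisson process on
$\R^d\times(0,\infty)$ with Lebesgue intensity. A point $(x,s)$ has
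\emph{position} $x$ and \emph{score}, or arrival time, $s$. Write $P_u$
for the set of positions with scores at most $u$, and $\sF_u$ for the
$\sigma$-algebra generated by the corresponding points. Expected numbers
of tuples of points are computed by the multivariate Mecke formula
\cite[Theorem~4.4]{LP}.

The open ball of radius $R$ around $z$ is $B_R(z)$, and $B_R:=B_R(0)$.
We put $Q:=[0,1)^d$ and $U_k:=\{y:\dist(y,U)<k\}$ for $U\subset\R^d$,
and write $|U|$ for the volume. Constants $C$ may change from line to
line. They depend only on $d$ and on the radii and exponents fixed in
the statement at hand.

For $r\in[1,2]$, a point $(x,s)\in P$ is \emph{$r$-accepted} if there is
no $r$-accepted $(y,s')$ with $s'<s$ and $|x-y|<r$. To see that this is
a definition, call a sequence of points of $P$ a \emph{chain} if its
scores decrease and consecutive positions are less than $2$ apart. The
expected number of chains of $n$ points starting in $B_R\times(0,T]$ is
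\begin{equation}\label{eq:chains}
  |B_R|\,|B_2|^{n-1}T^n/n!\,.
\end{equation}
Thus the recursion almost surely terminates, simultaneously for all $r$.
Let $\Xi^r_u$ be the set of positions $r$-accepted by time $u$, and let
\[
  A^r_u:=\{y\in\R^d:\dist(y,\Xi_u^r)\geq r\}
\]
be the \emph{available set}. We omit $r$ from the notation when $r=1$.
The number of accepted points in a ball of given radius is bounded by a
deterministic constant. We often use this to bound the expected number
of exceptional points or tuples by $C$ times the probability that there
is one.

The accepted points with their scores form a stationary marked point
process $X$. Put $\rho(u):=\ex\,X(Q\times(0,u])$. The score $\xi$ at the
origin of the Palm version of $X$ satisfies
\[
  \pr(\xi>u)=\big(\rho(\infty)-\rho(u)\big)/\rho(\infty).
\]
Let $\kappa(\eps)$ be the intensity of unordered pairs of points of $X$
whose positions are at distance at most $1+\eps$.

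\subsection{Two elementary estimates}

\begin{lemma}\label{lem:range}
  There is a constant $C_0$ such that, for $T\geq1$, the following holds
  with probability at least $1-Ce^{-T}$. For all $r\in[1,2]$, the set
  $\Xi_T^r\cap B_T$ does not change when $P$ is replaced by its
  restriction to $B_{C_0T}\times(0,T]$.
\end{lemma}
\begin{proof}
  It suffices that no chain starting in $B_T\times(0,T]$ leaves
  $B_{C_0T}$. Such a chain has at least $n=\lceil(C_0-1)T/2\rceil$
  points. For large $C_0$, \eqref{eq:chains} with $R=T$ is at most
  $CT^de^{-2T}$.
\end{proof}

Throughout, set
\[
  h(u):=u^{-1/d}(\log u)^{2/d}.
\]
Let $U$ be a union of at most two balls of fixed radius. Denote by
$\sD(U,u)$ the event that every ball of radius $h(u)$ centred in $U$
meets $P_u$. Covering $U$ by balls of radius $h(u)/2$ shows that
\begin{equation}\label{eq:cover}
  \pr\big(\sD(U,u)^c\big)\leq Cu\exp\{-(\log u)^2/C\}.
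\end{equation}
Every point of $P_u$ is within distance $r$ of $\Xi_u^r$. Hence, on
$\sD(U,u)$,
\begin{equation}\label{eq:shallow}
  \dist(y,\Xi_u^r)\leq r+h(u),\qquad y\in U,\ r\in[1,2].
\end{equation}

\section{Tail behavior of the scores}\label{sec:tail}

\subsection{Cages}

For a finite set $S\subset\R^d$, let $c(S)$ and $m(S)$ be the centre and
the radius of the smallest closed ball containing $S$. Call $S$
\emph{centred} if it has at least two points, is affinely independent,
lies on the boundary of this ball, and has $c(S)$ in the relative
interior of its convex hull. By Carath\'eodory's theorem, every finite
set with at least two points has a centred subset with the same smallest
ball.

A centred set of $d+1$ points can be written as
$\{c+m\theta_0,\dots,c+m\theta_d\}$, where
$\theta=(\theta_0,\dots,\theta_d)$ belongs to the set $\bS$ of tuples of
unit vectors with $0$ in the interior of $\conv\theta$. In these
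coordinates the Blaschke--Petkantschin formula
\cite[Theorem~7.3.1]{SW} reads
\begin{equation}\label{eq:BP}
  \dx x_0\cdots\dx x_d=d!\,m^{d^2-1}|\conv\theta|\,\dx c\,\dx m\,\dx\theta,
\end{equation}
where $\dx\theta$ is the product of the spherical Lebesgue measures.

\begin{definition}
  Let $\Xi$ be locally finite and $r\in[1,2]$. A \emph{cage} of $\Xi$ is
  a centred set $S\subset\Xi$ of $d+1$ points such that
  $\dist(c(S),\Xi)=m(S)\geq r$. Its \emph{width} is $w:=m(S)/r-1$.
\end{definition}

For $r=1$, the hole inside a narrow cage is approximately a translate of
$w\Delta_\theta$, where
\[
  \Delta_\theta:=\{y:\langle y,\theta_i\rangle\leq1,\ i=0,\dots,d\},
  \qquad V(\theta):=|\Delta_\theta|\geq|B_1|.
\]
For $\theta\in\bS$ and $\bs=(s_0,\dots,s_d)\in(0,\infty)^{d+1}$, add the
points $(\theta_i,s_i)$ to $P$ and construct the packing with $r=1$. For
$T\in(0,\infty]$, let $p_T(\theta,\bs)$ be the probability that all the
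added points are accepted and that no point of $B_1\times(0,T]$ is
accepted. Define
\begin{equation}\label{eq:mu}
  \mu_T(\dx\theta,\dx\bs):=\boldsymbol{1}\{\max_i s_i\leq T\}\,
  \frac{|\conv\theta|}{d+1}\,p_T(\theta,\bs)\,\dx\theta\,\dx\bs,
  \qquad \mu:=\mu_\infty .
\end{equation}
The measure $\mu$ describes cages of width zero in the saturated
packing. Its finiteness is not clear from the definition, since the
scores $s_i$ range over an unbounded set.

\subsection{Main results}

\begin{theorem}\label{thm:main}
  For every $d\geq2$, the constants
  \[
    \lambda_d:=\int\dx\mu,\qquad
    K_d:=\Gamma(1+1/d)\int V(\theta)^{-1/d}\,\dx\mu
  \]
  are finite and positive, and the following statements hold.
  \begin{enumerate}[(i)]
  \item There is a $\delta=\delta(d)>0$ such that
    \[
      \rho(\infty)-\rho(u)=K_d\,u^{-1/d}+O(u^{-1/d-\delta})
      \quad\text{as }u\toi.
    \]
  \item As $\eps\downarrow0$, we have
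    $\kappa(\eps)\sim d\lambda_d\,\eps\log(1/\eps)$.
  \end{enumerate}
\end{theorem}

Since $\rho'(u)=\pr(0\in A_u)$ is monotone, (i) also shows that the
volume fraction of the available set is asymptotic to
$d^{-1}K_du^{-1-1/d}$.

Recall from \cite{BMP} that the tail configuration with constant scaling
function is the limit in distribution of the Palm version of $X$,
conditioned on $\xi>u$ and with all scores divided by $u$. Point
measures converge vaguely here, a set being bounded if its positions are
bounded and its scores are bounded away from zero.

\begin{theorem}\label{thm:extremes}
  Let $d\geq2$ and let $\eta$ be a random variable with
  $\pr(\eta>y)=y^{-1/d}$, $y\geq1$.
  \begin{enumerate}[(i)]
  \item The tail configuration of $X$ exists and consists of the single
    point $(0,\eta)$.
  \item Given $\xi>u$, the variable $\xi/u$ and the positions and scores
    of the $d+1$ nearest neighbors of the origin, listed in random
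    order, converge jointly in distribution to $(\eta,\theta,\bs)$ as
    $u\toi$. Here $(\theta,\bs)$ is independent of $\eta$, and its law is
    proportional to $V^{-1/d}\mu$.
  \item Let $a_\tau:=(K_d\tau^d)^d$. As $\tau\toi$, the point process
    \[
      \big\{(x/\tau,s/a_\tau):(x,s)\in X,\ x\in[0,\tau]^d\big\}
    \]
    converges in distribution to the Poisson process on
    $[0,1]^d\times(0,\infty)$ with intensity
    $\dx x\,d^{-1}s^{-1-1/d}\dx s$.
  \end{enumerate}
\end{theorem}

In particular, the extremal index of $X$ is one, and the time $M_\tau$
of the last acceptance in $[0,\tau]^d$ satisfies
\[
  \lim_{\tau\toi}\pr\big(M_\tau\leq y\,K_d^d\,\tau^{d^2}\big)
  =\exp\{-y^{-1/d}\},\qquad y>0.
\]

\begin{example}[continuation of Example~\ref{ex:one}]
  For $d=1$ the intensity of cages per unit width tends to
  $\lambda_1=2e^{-2\gamma_E}$ at width zero, and $V\equiv2$. The formula
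  for $K_d$ returns the value $e^{-2\gamma_E}$ given by R\'enyi's
  solution.
\end{example}

\begin{remark}
  Theorem~\ref{thm:main}(ii) concerns the pair correlation integrated
  over $[1,1+\eps]$; we do not prove the pointwise version. The exponent
  $\delta$ produced by the proof is very small, and we do not evaluate
  $K_d$ in closed form.
\end{remark}

\section{Local structure of the available set}\label{sec:local}

\subsection{Shallow holes}

\begin{lemma}\label{lem:trap}
  Let $r\in[1,2]$, $0<h\leq1/10$, and let $\Xi$ be locally finite.
  Assume that $\dist(y,\Xi)\geq r$ and that $\dist(y',\Xi)\leq r+h$ for
  all $y'\in B_1(y)$. Then
  \begin{enumerate}[(i)]
  \item there is a centred set $S\subset\Xi\cap B_4(y)$ with
    $r\leq m(S)\leq r+h$ and $|c(S)-y|\leq3\sqrt h$;
  \item at least $d+1$ points $x\in\Xi$ satisfy
    $r\leq|x-y|\leq r+4\sqrt h$.
  \end{enumerate}
\end{lemma}
\begin{proof}
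  Take $y=0$ and note that $(r+h)^2\leq r^2+5h$. The function
  \[
    G(z):=\min_{x\in\Xi\cap B_4}\big(|x|^2-2\langle x,z\rangle\big)
  \]
  is concave and equals $\dist(z,\Xi)^2-|z|^2$ on $B_1$. Thus
  $G(0)\geq r^2$, while $G(z)<r^2$ if $|z|=3\sqrt h$. So $G$ attains its
  maximum at some $z^*$ with $|z^*|<3\sqrt h$.

  Let $S_0$ be the set of points of $\Xi$ nearest to $z^*$. Then
  $m(S_0)\leq r+h$. By maximality, $0$ is a convex combination
  $\sum\beta_xx$ of the points of $S_0$. With $c=c(S_0)$,
  \[
    m(S_0)^2\geq\sum\beta_x|x-c|^2=\sum\beta_x|x|^2+|c|^2\geq r^2+|c|^2 .
  \]
  Hence $m(S_0)\geq r$ and $|c|^2\leq5h$. Passing to a centred subset
  proves (i).

  For a unit vector $e$, let $x$ be a point of $\Xi$ nearest to
  $3\sqrt h\,e$. Then $|x|\leq r+4\sqrt h$, and
  $G(3\sqrt h\,e)<r^2\leq|x|^2$ gives $\langle x,e\rangle>0$. For any $d$
  vectors there is a unit vector having nonpositive scalar product with
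  all of them, and (ii) follows.
\end{proof}

\subsection{Regular cages}

Fix a sufficiently small constant $\zeta_0=\zeta_0(d)>0$. For
$\zeta\in(0,\zeta_0]$, a cage $S$ of $\Xi$ is \emph{$\zeta$-regular} if
\[
  w\leq\zeta^4,\qquad B_\zeta\subset\conv\theta,\qquad
  \dist(c(S),\Xi\setminus S)\geq(1+\zeta)m(S).
\]
Its \emph{hole} is
$H(S):=\{y\in B_{\zeta r}(c(S)):\dist(y,S)\geq r\}$. These notions are
invariant under a simultaneous dilation of $\Xi$ and $r$, so it suffices
to study them for $r=1$.

For $\theta\in\bS$, let $\beta_i>0$ be determined by
$\sum\beta_i\theta_i=0$ and $\sum\beta_i=1$, and put
\[
  \psi_\theta(t):=\sum_{i=0}^d\big(1-(1-\beta_it)_+^d\big),\qquad t\geq0.
\]
This function is concave, $\psi_\theta(t)\leq dt$, and
$\psi_\theta(t)\sim dt$ as $t\downarrow0$.

\begin{lemma}\label{lem:hole}
  Let $r=1$, and let $S$ be a $\zeta$-regular cage of $\Xi$.
  \begin{enumerate}[(i)]
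  \item The hole $H(S)$ contains $B_w(c(S))$ and lies within distance
    $2w/\zeta$ of $c(S)$. If $y\in H(S)$, then $|y-x|\leq1+\zeta/4$ for
    $x\in S$ and $|y-x|>1+\zeta/2$ for $x\in\Xi\setminus S$. In
    particular, $H(S)$ is available, and no other cage has its centre in
    $H(S)$.
  \item If $w>0$, then $|H(S)|=V(\theta)w^d(1+O(w/\zeta^2))$. If $Y$ is
    uniform on $H(S)$, then, uniformly in $\eps>0$,
    \[
      \ex\,\#\{x\in S:|Y-x|\leq1+\eps\}
      =\psi_\theta(\eps/w)\big(1+O(w/\zeta^2)\big).
    \]
  \end{enumerate}
\end{lemma}
\begin{proof}
  Take $c(S)=0$, write $m=1+w$ and $a(y):=(m^2-1+|y|^2)/(2m)$. Then
  \begin{equation}\label{eq:power}
    |y-m\theta_i|^2-1=2m\big(a(y)-\langle y,\theta_i\rangle\big).
  \end{equation}
  For $y\in H(S)$ this gives
  $\zeta|y|\leq\max_i\langle y,\theta_i\rangle\leq a(y)\leq w+\zeta|y|/2$,
  so that $|y|\leq2w/\zeta\leq2\zeta^3$. The remaining bounds in (i)
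  follow from the triangle inequality. A cage centred at $y\in H(S)$
  consists of $d+1$ points of $\Xi$ nearest to $y$, so it equals $S$.

  On the ball $\{|y|\leq2w/\zeta\}$ we have $a(y)=w(1+O(w/\zeta^2))$ and
  $\langle y,\nabla a(y)\rangle=O(w^2/\zeta^2)$. The radial map
  $\Psi(y):=y/a(y)$ is therefore injective there, with Jacobian
  $w^{-d}(1+O(w/\zeta^2))$. Its image contains the closed ball of radius
  $1/\zeta$, and hence $\Delta_\theta$. By \eqref{eq:power}, $\Psi$ maps
  $H(S)$ onto $\Delta_\theta$, which gives the volume. Moreover,
  \[
    |y-m\theta_i|-1=w\big(1-\langle\Psi(y),\theta_i\rangle\big)
    \big(1+O(w/\zeta^2)\big),\qquad y\in H(S).
  \]
  The numbers $\beta_i(1-\langle z,\theta_i\rangle)$ are the barycentric
  coordinates of $z$ in $\Delta_\theta$. For uniform $z$, each has
  distribution function $1-(1-t)_+^d$. By concavity, a relative error in
  the argument of $\psi_\theta$ causes at most the same relative error in
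  its value. This proves (ii).
\end{proof}

\subsection{Calm regions}

\begin{definition}
  The $r$-packing is \emph{calm} in $U\subset\R^d$ at time $v$ if either
  $A_v^r\cap U=\varnothing$, or $A^r_v\cap U_{2r}$ is the hole of a
  $\zeta$-regular cage of $\Xi_v^r$ for some $\zeta\in[1/v,\zeta_0]$.
\end{definition}

Suppose that the packing is calm in $U$ and $A_v^r\cap U\neq\varnothing$.
By Lemma~\ref{lem:hole}(i), the hole and the ball of radius
$(1+\zeta)m(S)$ around $c(S)$ lie in $U_{2r}$. Nothing is accepted in
$U_{2r}$ until a point arrives in the hole. That point is accepted and
makes the whole hole unavailable. Consequently, a packing that is calm in
$U$ at time $v$ accepts at most one more point in $U$, and it is calm in
every subset of $U$ at every time $v'\geq v$.

\begin{proposition}\label{prop:calm}
  For every $R\geq1$ there is a $\delta_0\in(0,1)$ such that the
  following holds for all $v\geq2$ and $z\in\R^d$.
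  \begin{enumerate}[(i)]
  \item Outside an event of probability at most $Cv^{-\delta_0}$, all the
    $r$-packings, $r\in[1,2]$, are calm in $B_R\cup B_R(z)$ at time $v$.
  \item For each $r'\in[1,2]$ there is an event of probability at most
    $Cv^{-\delta_0}$, determined by the points of $P$ with positions in
    $B_{R+8}(z)$, outside of which $A^r_v\cap B_R(z)=\varnothing$ for all
    $r\in[r',r'+1/v]\cap[1,2]$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  We may assume that $v$ is large. Let $U=B_R\cup B_R(z)$, and let
  $k_0=k_0(d,R)$ bound the number of accepted points in $U_8$. For a large
  $b=b(d)$ put
  \[
    v_j:=v^{b^{-j}},\qquad h_j:=h(v_j),\qquad\zeta_j:=h_j^{1/4},
    \qquad j=0,\dots,k_0+1.
  \]
  For each $r$, one of the intervals $(v_{j+1},v_j]$, $0\leq j\leq k_0$,
  contains no $r$-acceptance in $U_8$. For this $j$,
  \begin{equation}\label{eq:gap}
    \Xi^r_{v_j}\cap U_8\subset P_{v_{j+1}}.
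  \end{equation}

  (i) Let $\mathcal S_j$ be the family of centred sets
  $S\subset P_{v_{j+1}}\cap U_8$ with $m(S)\leq3$. Consider the following
  conditions, which do not involve $r$.
  \begin{enumerate}[(G1)]
  \item The event $\sD(U_5,v_j)$ occurs.
  \item $|m(S)-m(S')|>h_j$ for all distinct $S,S'\in\mathcal S_j$.
  \item $\big||x-c(S)|-m(S)\big|>3\zeta_j$ for all $S\in\mathcal S_j$ and
    $x\in P_{v_{j+1}}\setminus S$.
  \item Every $S\in\mathcal S_j$ with $d+1$ points has
    $B_{\zeta_j}\subset\conv\theta$.
  \end{enumerate}
  Condition (G1) is controlled by \eqref{eq:cover}, and (G3) fails with
  probability at most $Cv_{j+1}^{d+2}\zeta_j$.

  If (G4) fails, some $d$ of the vectors $\theta_i$ have determinant at
  most $C\zeta_j$ in absolute value. One of them is then within
  $C\zeta_j^{1/d}$ of the span of the preceding ones. By \eqref{eq:BP},
  this has probability at most $Cv_{j+1}^{d+1}\zeta_j^{1/d}$.

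  For (G2), note that the squared radius of a centred set is a rational
  function of its points, with a Gram determinant as denominator. If
  $S\neq S'$, one of the two radii depends on a point which does not enter
  the other. Thus, after clearing denominators, $|m(S)-m(S')|\leq h_j$
  implies $|q|\leq Ch_j$ for one of finitely many nonzero polynomials $q$
  in at most $2d+2$ points. For a nonzero polynomial of degree at most
  $k$, the set $\{|q|\leq t\}$ has measure $O(t^{1/k})$ in any bounded
  region, see \cite{CW}. So (G2) fails with probability at most
  $Cv_{j+1}^{2d+2}h_j^{1/k}$, where $k=k(d)$. This bound is uniform in
  $z$: for large $|z|$ each set lies near one of the two balls, and radii
  are invariant under translations.

  Since $v_{j+1}=v_j^{1/b}$, we can choose $b$ so that each of these
  probabilities is bounded by a constant times a negative power of $v_j$.
  Hence (G1)--(G4) hold for all $j\leq k_0$ with probability at least
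  $1-Cv^{-\delta_0}$.

  Assume that they hold, fix $r$, and take $j$ as in \eqref{eq:gap}. It
  suffices to show that the packing is calm in $U$ at time $v_j$, and we
  may assume that $A^r_{v_j}$ meets $U$. By \eqref{eq:shallow},
  Lemma~\ref{lem:trap} applies to $\Xi^r_{v_j}$ at every
  $y\in A^r_{v_j}\cap U_4$. It yields a set $S\in\mathcal S_j$ with
  $m(S)\in[r,r+h_j]$ and $|c(S)-y|\leq3\zeta_j^2$. By (G2), $S$ is the
  same for all these $y$.

  The points provided by Lemma~\ref{lem:trap}(ii) are within $7\zeta_j^2$
  of the sphere of radius $m(S)$ around $c(S)$. By \eqref{eq:gap} and (G3)
  they belong to $S$, so $S$ has $d+1$ points. Any other
  $x\in\Xi^r_{v_j}$ satisfies
  $|x-c(S)|\geq r-3\zeta_j^2\geq m(S)-3\zeta_j$. By \eqref{eq:gap} and
  (G3) again,
  \[
    |x-c(S)|>m(S)+3\zeta_j\geq(1+\zeta_j)m(S).
  \]
  Together with (G4), this shows that $S$ is a $\zeta_j$-regular cage. All
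  of $A^r_{v_j}\cap U_4$ lies within $3\zeta_j^2$ of $c(S)$, and hence in
  $H(S)$. Since $H(S)$ is available and meets $U$, it equals
  $A^r_{v_j}\cap U_{2r}$. Finally, $\zeta_j\geq1/v_j$.

  (ii) Now take $U=B_R(z)$. Consider the event that, for some $j\leq k_0$,
  either (G1) fails or some $S\in\mathcal S_j$ has
  $m(S)\in[r',r'+2h_j]$. It is determined by the points with positions in
  $U_8$. Since $1/v\leq h_j$, Lemma~\ref{lem:trap}(i) and \eqref{eq:gap}
  show that it occurs whenever $A_v^r$ meets $U$ for some
  $r\in[r',r'+1/v]$. By homogeneity, the Lebesgue measure of
  $\{(x_0,\dots,x_k):x_0\in U_8,\ m(\{x_0,\dots,x_k\})\leq t\}$ is a
  constant multiple of $t^{kd}$. The expected number of the sets $S$ above
  is therefore at most $Cv_{j+1}^{d+1}h_j$, which again is bounded by a
  constant times a negative power of $v$.
\end{proof}

\section{Varying the diameter}\label{sec:vary}

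\subsection{Points accepted for some diameter}

Let $L_R(u)$ be the number of points of $P$ in $B_R\times(0,u]$ that are
$r$-accepted for at least one $r\in[1,2]$. The number of all points in
this set is of order $u$.

\begin{proposition}\label{prop:few}
  For all $R,\chi,p>0$ and $u\geq2$,
  \[
    \pr\big(L_R(u)>u^\chi\big)\leq Cu^{-p}.
  \]
\end{proposition}
\begin{proof}
  We may assume that $\chi\leq1$ and that $u$ is large. Put
  $T:=u^{\chi/(4d+4)}$.

  \emph{Arrivals before $T$.} Outside an event of probability $Ce^{-T}$,
  the conclusion of Lemma~\ref{lem:range} holds and $P$ has at most
  $CT^{d+1}$ points in $B_{C_0T}\times(0,T]$. The packing of these points
  changes only when $r$ crosses one of their mutual distances. Thus
  $\Xi^r_T\cap B_T$ belongs, for all $r$, to an $\sF_T$-measurable list
  $\mathcal L$ of at most $CT^{2d+2}$ sets.

  \emph{The active region.} Call a cube $z+Q$, $z\in\Z^d$,
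  \emph{$r$-open} if it meets $A^r_T$. Start with the $n_R$ cubes meeting
  $B_R$, and keep adding $r$-open cubes at distance less than $2$ from the
  current union. Denote the resulting union by $W^r$.

  If $W^r$ has at least $n$ cubes, then one of finitely many deterministic
  families of $n-n_R$ cubes is entirely $r$-open. We apply
  Proposition~\ref{prop:calm}(ii) with radius $d$ and $v=T$ to these
  cubes. At least $(n-n_R)/C$ of them are far enough apart for the
  corresponding events to be independent. Cover $[1,2]$ by at most $T+1$
  intervals of length $1/T$. A union bound shows that, for a sufficiently
  large fixed $n$, with probability at least $1-Cu^{-p}$ every $W^r$ has
  fewer than $n$ cubes.

  On this event $W^r$ belongs to a deterministic finite family
  $\mathcal W$ of bounded sets, independent of $u$. Let $n'$ bound the
  number of accepted points in any member of $\mathcal W$. By
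  construction, a point $r$-accepted after time $T$ at distance less than
  $2$ from $W^r$ lies in $W^r$.

  \emph{Records.} Take $\Xi\in\mathcal L$, $W\in\mathcal W$, and points
  $(x_1,s_1),\dots,(x_k,s_k)$ of $P$ with positions in $W$, where
  $0\leq k\leq n'$ and $T=s_0<s_1<\dots<s_k\leq u$. Put
  \[
    f:=\dist(\,\cdot\,,\Xi\cup\{x_1,\dots,x_k\}).
  \]
  Call a point $(x,s)$ of $P$ in $W\times(s_k,u]$ a \emph{record} if
  $f(x)>f(y)$ for all earlier points $(y,s')$ of $P$ in this set. This
  notion does not involve $r$.

  Suppose that $\Xi=\Xi_T^r\cap B_T$, $W=W^r$, and that the $k$ given
  points are the first ones $r$-accepted in $W$ after $T$. Then the next
  point $r$-accepted in $W$ is the first arrival in $W$ after $s_k$ with
  $f\geq r$. If its score is at most $u$, it is therefore a record.

  Among $l$ independent identically distributed values, break ties at
  random. The record indicators are then independent with means
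  $1,1/2,\dots,1/l$. So the number $N$ of strict records satisfies
  $\ex\,2^N\leq l+1$. Condition on $\sF_T$, on the event that
  $\mathcal L$ has at most $CT^{2d+2}$ members, and apply the Mecke
  formula to the $k$ points. The expected number of choices of $\Xi$, $W$
  and these points for which there are more than $(\log u)^2$ records is
  at most
  \[
    CT^{2d+2}u^{n'+1}\,2^{-(\log u)^2}\leq Cu^{-p}.
  \]
  If there is no such choice, each initial segment of accepted points has
  at most $(\log u)^2$ continuations as $r$ varies. Counting the points
  before and after $T$, we get
  \[
    L_R(u)\leq CT^{d+1}+CT^{2d+2}(\log u)^{2n'}\leq u^\chi. \qedhere
  \]
\end{proof}

\subsection{Averaging over the diameter}

From now on, $R:=d+4$, and $\delta_0$ is the exponent of
Proposition~\ref{prop:calm} for the radius $2R+1$. Let $\sC(\eps,u)$ be
the event that some set $S\subset\Xi_u\cap B_R$ of at most $d+1$ points
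has $m(S)\in[1,1+\eps]$ or $\diam S\in[1,1+\eps]$.

\begin{proposition}\label{prop:average}
  For every $\chi>0$, and all $2\leq T\leq u$, $\eps\in(0,1]$ and
  $z\in\R^d$,
  \[
    \pr\big(\sC(\eps,u),\text{ the packing is not calm in }
    B_R\cup B_R(z)\text{ at time }T\big)
    \leq C(1+|z|)\,\eps\,u^\chi\,T^{-\delta_0}.
  \]
\end{proposition}
\begin{proof}
  The map $(x,s)\mapsto(rx,s/r^d)$ preserves the law of $P$ and takes the
  $1$-packing to the $r$-packing of the transformed input. Hence, for each
  $r\in[1,2]$, the probability in question is at most that of the
  following two events occurring together:
  \begin{enumerate}[(a)]
  \item some $S\subset\Xi_u^r\cap B_{2R}$ of at most $d+1$ points has
    $m(S)$ or $\diam S$ in $[r,r+2\eps]$;
  \item the $r$-packing is not calm in $B_{2R}\cup B_{2R}(rz)$ at time
    $2^{-d}T$.
  \end{enumerate}
  Cover the segment from $z$ to $2z$ by at most $2+|z|$ unit balls. By
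  Proposition~\ref{prop:calm}(i), the events in (b), for all $r$, are
  contained in one event $F$ with $\pr(F)\leq C(1+|z|)T^{-\delta_0}$.

  As $r$ varies, at most $L_{2R}(u)^{d+1}$ sets $S$ can appear in (a).
  Each of them does so for a set of values $r$ of measure at most $4\eps$.
  Integrating over $r\in[1,2]$ bounds our probability by
  $4\eps\,\ex[L_{2R}(u)^{d+1}\boldsymbol 1_F]$. The variable $L_{2R}(u)$
  is dominated by a Poisson variable with mean $Cu$. So
  Proposition~\ref{prop:few} and the Cauchy--Schwarz inequality give
  \[
    \ex\big[L_{2R}(u)^{d+1}\boldsymbol 1_F\big]\leq u^\chi\pr(F)+Cu^{-1},
  \]
  and $u^{-1}\leq T^{-\delta_0}$.
\end{proof}

For large $u$, Lemma~\ref{lem:trap} and \eqref{eq:shallow} show that
\begin{equation}\label{eq:late}
  \{A_u\cap Q\neq\varnothing\}\subset\sC(h(u),u)\cup\sD(B_R,u)^c .
\end{equation}
If two points are accepted after time $u$ in $B_R\cup B_R(z)$, the packing
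is not calm there at time $u$. Proposition~\ref{prop:average} with $T=u$,
together with \eqref{eq:late} and \eqref{eq:cover}, thus yields the
anticlustering bound
\begin{multline}\label{eq:two}
  \pr\big(X\text{ has two distinct points with scores above }u,
  \text{ one in }Q\text{ and one in }z+Q\big)\\
  \leq C(1+|z|)\,u^{-1/d-\delta_0/2},\qquad z\in\Z^d.
\end{multline}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:extremes}}
\label{sec:proof}

In this section $r=1$.

\subsection{The intensity of narrow cages}

List the points of each cage of $\Xi_T$ in uniformly random order, and
mark the cage by $(\theta,\bs,w)$, where $\bs$ collects their scores. Let
$\nu_T$ be the expected counting measure of the marks of the cages centred
in $Q$.

Call a cage $S$ of $\Xi_T$ \emph{isolated} if it is $\zeta$-regular for
some $\zeta\in[1/T,\zeta_0]$ and $A_T\cap B_2(c(S))=H(S)$. Define
$\nu_T^*$ like $\nu_T$, counting only isolated cages. Its total mass is
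bounded uniformly in $T$. If the packing is calm in $B_R$ at time $T$,
then, by Lemma~\ref{lem:hole}(i), at most one cage is centred in $Q$, and
such a cage is isolated. Write $\|\cdot\|$ for the total variation norm
and $\|\cdot\|_h$ for that of the restriction to $\{w\leq h\}$.

\begin{proposition}\label{prop:density}
  The measure $\mu$ is finite and nonzero, and
  \[
    \|\nu_T^*-\mu\otimes\Leb\|_h\leq Ch\big(T^{-\delta_0/2}+T^{d+2}h\big),
    \qquad T\geq2,\ 0<h\leq1.
  \]
\end{proposition}
\begin{proof}
  Define $p_T(\theta,\bs;w)$ like $p_T(\theta,\bs)$, with the positions
  $(1+w)\theta_i$ in place of $\theta_i$ and $B_{1+w}$ in place of $B_1$.
  By the Mecke formula and \eqref{eq:BP}, $\nu_T$ has the density
  \[
    \boldsymbol{1}\{\max_is_i\leq T\}\,\frac{|\conv\theta|}{d+1}\,
    (1+w)^{d^2-1}\,p_T(\theta,\bs;w).
  \]
  In particular, $\|\nu_T\|_h\leq CT^{d+1}h$.

  The packing up to time $T$ is determined by the order of the scores and
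  by the list of pairs at distance less than $1$. Suppose that no
  $|\theta_i-\theta_j|$ lies in $[1-w,1]$, which excludes a set of
  $\theta$ of measure $O(w)$. Then the events defining $p_T(\theta,\bs;w)$
  and $p_T(\theta,\bs)$ coincide, unless $P_T$ has a point within $w$ of a
  unit sphere centred at $0$ or at some $\theta_i$. The latter has
  probability at most $CTw$. Therefore
  \begin{equation}\label{eq:fixedT}
    \|\nu_T-\mu_T\otimes\Leb\|_h\leq CT^{d+2}h^2 .
  \end{equation}

  Next, compare the cages of $\Xi_T$ and of $\Xi_{T^2}$ with centre in $Q$
  and width at most $h$. If either family is nonempty, then $\sC(h,T^2)$
  occurs and $A_T$ meets $Q$. By Proposition~\ref{prop:average} with
  $\chi=\delta_0/4$, the probability that this happens while the packing
  is not calm in $B_R$ at time $T$ is at most $ChT^{-\delta_0/2}$. If it
  is calm, the two families can differ only when the first one consists of
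  an isolated cage whose hole receives a point during $(T,T^2]$. Given
  $\sF_T$, this has probability at most $CT^2(hT)^d$ by
  Lemma~\ref{lem:hole}(i). Hence
  \[
    \|\nu_T-\nu_{T^2}\|_h\leq Ch\big(T^{-\delta_0/2}+T^{2d+3}h^d\big).
  \]
  Take $h=T^{-2d-5}$ and apply \eqref{eq:fixedT} at $T$ and at $T^2$.
  After division by $h$, we obtain
  \[
    \|\mu_T-\mu_{T^2}\|\leq CT^{-\delta_0/2}.
  \]
  So the measures $\mu_{T^{2^k}}$ converge in total variation as $k\toi$.
  Their densities converge pointwise to the density of $\mu$. It follows
  that $\mu$ is finite and $\|\mu_T-\mu\|\leq CT^{-\delta_0/2}$.

  Proposition~\ref{prop:average} also gives
  $\|\nu_T-\nu_T^*\|_h\leq ChT^{-\delta_0/2}$ for every $h\leq1$. With
  \eqref{eq:fixedT}, this proves the stated estimate.

  It remains to show that $\mu\neq0$. Let $\theta^*$ be the vertices of a
  regular simplex inscribed in the unit sphere. Their mutual distances
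  exceed $1$, and $B_{1/d}\subset\conv\theta^*$. Extend $\theta^*$ to a
  maximal subset of the sphere with mutual distances at least $1$. By
  maximality, every unit vector has scalar product greater than $1/2$ with
  some member. Hence the open unit balls around the members cover the
  compact set $\{1/d\leq|y|\leq1\}$.

  Multiply the additional members by a factor slightly greater than $1$.
  All mutual distances now exceed $1$, the additional members lie outside
  the closed unit ball, and the covering persists. These properties
  survive small perturbations of all the points. Moreover, for $\theta$
  near $\theta^*$ we have $B_{1/(2d)}\subset\conv\theta$, so the balls
  $B_1(\theta_i)$ cover $\{0<|y|<1/d\}$.

  With positive probability, the restriction of $P$ to $B_3\times(0,1]$
  consists of exactly one point near each additional member. If
  $\bs\in(0,1)^{d+1}$, all these points and all $(\theta_i,s_i)$ are then
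  accepted, and after time $1$ the only available point in $B_1$ is the
  origin. Thus $p_\infty(\theta,\bs)>0$ on a set of positive measure.
\end{proof}

Since $|B_1|\leq V<\infty$ on $\bS$, both $\lambda_d$ and $K_d$ are finite
and positive.

\subsection{The tail of the scores}

For large $u$, put
\[
  \gamma:=\frac{\delta_0}{4d(d+2)},\qquad\delta:=\frac{\gamma\delta_0}4,
  \qquad T:=u^\gamma,\qquad h:=h(u).
\]
Then $T^{-\delta_0/2}=u^{-2\delta}$ and $T^{d+2}h\leq u^{-2\delta}$, so
Proposition~\ref{prop:density} gives
\begin{equation}\label{eq:TV}
  \|\nu_T^*-\mu\otimes\Leb\|_{h'}\leq Ch'u^{-2\delta},\qquad0<h'\leq h.
\end{equation}

For an isolated cage $S$ of $\Xi_T$, exactly one point is accepted in
$B_2(c(S))$ after time $T$, namely the first arrival in $H(S)$. Call this
point \emph{caged}. Given $\sF_T$, its position is uniform on $H(S)$, and
its score minus $T$ is an independent exponential variable with rate
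$|H(S)|$. The correspondence between isolated cages and caged points is a
bijection commuting with translations, so intensities may be computed on
either side.

If the packing is calm in $B_R$ at time $T$, every point accepted in $Q$
after $T$ is caged. By \eqref{eq:late}, \eqref{eq:cover} and
Proposition~\ref{prop:average} with $\chi=\delta$,
\begin{equation}\label{eq:uncaged}
  \ex\,\#\{(x,s)\in X:x\in Q,\ s>u,\ (x,s)\text{ is not caged}\}
  \leq Cu^{-1/d-\delta}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
  Let $f(\theta,\bs)$ be measurable with values in $[0,1]$. Weight each
  caged point with score above $u$ by the value of $f$ at its cage. The
  resulting intensity is
  \[
    I_f(u):=\ex\sum_Sf(\theta,\bs)\,e^{-(u-T)|H(S)|},
  \]
  where the sum runs over isolated cages centred in $Q$. If $w>h$, then
  $|H(S)|\geq|B_h|$, and the exponential is at most
  $\exp\{-(\log u)^2/C\}$. If $w\leq h$, then
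  $w/\zeta^2\leq hT^2\leq u^{-2\delta}$ and $T/u\leq u^{-2\delta}$. So
  Lemma~\ref{lem:hole}(ii) gives
  \begin{equation}\label{eq:exp}
    e^{-(ku-T)|H(S)|}=e^{-kuV(\theta)w^d}+O(u^{-2\delta}),\qquad k=1,2.
  \end{equation}
  We used here that $|e^{-y(1+t)}-e^{-y}|\leq C|t|$ for $y\geq0$ and
  $|t|\leq1/2$. By \eqref{eq:TV},
  \[
    I_f(u)=\int f\int_0^he^{-uVw^d}\,\dx w\,\dx\mu+O(hu^{-2\delta}).
  \]
  Since $V\geq|B_1|$, the inner integral may be extended to infinity within
  the same error. Hence
  \begin{equation}\label{eq:If}
    I_f(u)=\Gamma(1+1/d)\,u^{-1/d}\int fV^{-1/d}\,\dx\mu
    +O(u^{-1/d-\delta}).
  \end{equation}
  Taking $f\equiv1$ and adding \eqref{eq:uncaged} proves the claim.
\end{proof}

\subsection{Pairs near contact}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
  Assign each pair to its later point. Let $\kappa(\eps;u)$ be the
  intensity of pairs at distance at most $1+\eps$ whose later point has
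  score in $(u,2u]$. For a fixed large $u_0$, the pairs with both scores
  at most $u_0$ contribute $O(\eps)$, by comparison with $P$. Those whose
  later score exceeds $\eps^{-d}$ contribute $O(\eps)$, by part (i). So
  consider $u_0\leq u\leq\eps^{-d}$.

  If the later point lies in $Q$ and is not caged, then $\sC(\eps,2u)$
  occurs and the packing is not calm in $B_R$ at time $T$. By
  Proposition~\ref{prop:average}, such pairs contribute
  $O(\eps u^{-\delta})$.

  If the later point is caged, its partner belongs to the cage, by
  Lemma~\ref{lem:hole}(i) and because $\eps\leq u^{-1/d}<1/(2T)$. By
  Lemma~\ref{lem:hole}(ii), the conditional expected contribution of an
  isolated cage $S$ is
  \[
    g(S)=\psi_\theta(\eps/w)\big(1+O(w/\zeta^2)\big)
    \big(e^{-(u-T)|H(S)|}-e^{-(2u-T)|H(S)|}\big).
  \]
  For $w>h$ this is at most $C\eps h^{-1}\exp\{-(\log u)^2/C\}$. For
  $w\leq u^{-2}$ it is at most $C(\eps/w)u(wT)^d\leq C\eps T^d/u$. Both
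  ranges therefore contribute $O(\eps u^{-\delta})$. For $u^{-2}<w\leq h$,
  \eqref{eq:exp} gives
  \[
    g(S)=\psi_\theta(\eps/w)(e^{-y}-e^{-2y})+O(u^{-2\delta}\eps/w),
    \qquad y:=uV(\theta)w^d .
  \]
  The first term is at most $d\eps/w$. Apply \eqref{eq:TV} on each of the
  $O(\log u)$ dyadic ranges of $w$, and then substitute $y$ for $w$. This
  yields
  \[
    \frac{\kappa(\eps;u)}{\eps}
    =\int\int_{Vu^{1-2d}}^{V(\log u)^2}
    \frac{\psi_\theta(t)}{d\cdot t}\,\frac{e^{-y}-e^{-2y}}{y}\,\dx y\,\dx\mu
    +O(u^{-\delta}),\qquad t:=\eps(uV/y)^{1/d}.
  \]
  The first fraction is at most one and tends to one as $t\to0$. The
  second has integral $\log2$ over $(0,\infty)$. Thus
  $\kappa(\eps;u)/\eps$ is bounded, and by dominated convergence it tends
  to $\lambda_d\log2$ when $u\toi$ and $\eps u^{1/d}\to0$. Now sum over
  the values $u=2^ku_0\leq\eps^{-d}$, of which there are
  $d\log(1/\eps)/\log2+O(1)$.
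\end{proof}

\subsection{Point process convergence}

\begin{proof}[Proof of Theorem~\ref{thm:extremes}]
  By Theorem~\ref{thm:main}(i), the conditional law of $\xi/u$ given
  $\xi>u$ converges to that of $\eta$. Fix $y\in(0,1)$ and a bounded set.
  By \eqref{eq:two} with $yu$ in place of $u$, the Palm probability that
  $\xi>u$ and another point in this set has score above $yu$ is
  $o(u^{-1/d})$. This proves (i).

  By Lemma~\ref{lem:hole}(i), the $d+1$ nearest neighbors of a caged point
  are the points of its cage. If $w\leq h$, their positions relative to it
  differ from $\theta$ by $O(hT)=o(1)$. The other points with scores above
  $u$ have intensity $o(u^{-1/d})$. Applying \eqref{eq:If} at $yu$,
  $y\geq1$, with uniformly continuous $f$, and dividing by
  $\rho(\infty)-\rho(u)$, we obtain (ii).

  For (iii), it suffices by Kallenberg's criterion
  \cite[Proposition~3.22]{Resnick} to prove convergence of the mean and of
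  the void probability for every finite union $B$ of rectangles in
  $[0,1]^d\times(y,\infty)$, $y>0$. Put
  $B^\tau:=\{(\tau x,a_\tau s):(x,s)\in B\}$ and $u:=ya_\tau$, so that
  $\tau^d$ is a constant multiple of $u^{1/d}$. Stationarity and
  Theorem~\ref{thm:main}(i) show that $\ex X(B^\tau)$ converges to the mass
  $\Lambda$ of $B$ under the limiting intensity.

  For each of the $O(\tau^d)$ cubes $z+Q$ meeting $[0,\tau]^d$, let $J_z$
  indicate that $X$ has a point in $B^\tau$ with position in this cube. By
  \eqref{eq:two} for $z=0$, we have $\sum_z\ex J_z\to\Lambda$.

  The caged points in $z+Q$ are determined by $\Xi_T\cap B_R(z)$ and by the
  later arrivals in $B_R(z)$. Compute them with $\Xi_T$ replaced by the
  packing of the points of $P$ in $B_{C_0T}(z)\times(0,T]$. Let $J'_z$
  indicate that one of the points so obtained lies in $B^\tau$. By
  \eqref{eq:uncaged} and Lemma~\ref{lem:range},
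  \[
    \sum_z\pr(J_z\neq J_z')\leq C\tau^d\big(u^{-1/d-\delta}+e^{-T}\big)\to0 .
  \]
  Each $J_z'$ is independent of the family $\{J'_{z'}:|z-z'|>2C_0T\}$. By
  the Chen--Stein bound \cite[Theorem~1]{AGG}, the total variation distance
  between $\sum_zJ_z'$ and a Poisson variable with the same mean is at most
  a constant times
  \[
    \sum_{|z-z'|\leq2C_0T}\ex J'_z\,\ex J'_{z'}
    +\sum_{0<|z-z'|\leq2C_0T}\ex[J'_zJ'_{z'}].
  \]
  Outside the exceptional event of Lemma~\ref{lem:range}, $J_z'=1$ implies
  that $z+Q$ contains a point of $X$ with score above $u$. By
  Theorem~\ref{thm:main}(i) and \eqref{eq:two}, the two sums are therefore
  bounded by
  \[
    C\tau^dT^d\big(u^{-2/d}+Tu^{-1/d-\delta_0/2}+e^{-T}\big).
  \]
  This tends to zero by the choice of $\gamma$. Hence
  $\pr(X(B^\tau)=0)\to e^{-\Lambda}$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aldous}
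D.~Aldous.
\newblock {\em Probability Approximations via the Poisson Clumping Heuristic}.
\newblock Springer, New York, 1989.

\bibitem{AGG}
R.~Arratia, L.~Goldstein, and L.~Gordon.
\newblock Two moments suffice for Poisson approximations: the Chen--Stein method.
\newblock {\em Ann. Probab.}, 17:9--25, 1989.

\bibitem{BMP}
B.~Basrak, I.~Molchanov, and H.~Planini\'c.
\newblock Extremal behavior of stationary marked point processes.
\newblock arXiv:2210.01474, 2022.

\bibitem{CW}
A.~Carbery and J.~Wright.
\newblock Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$.
\newblock {\em Math. Res. Lett.}, 8:233--248, 2001.

\bibitem{CO}
N.~Chenavier and M.~Otto.
\newblock Compound Poisson process approximation under $\beta$-mixing and stabilization.
\newblock arXiv:2310.15009, 2023.

\bibitem{CR}
N.~Chenavier and C.~Y. Robert.
\newblock Cluster size distributions of extreme values for the Poisson--Voronoi tessellation.
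\newblock {\em Ann. Appl. Probab.}, 28:3291--3323, 2018.

\bibitem{Ciesla}
M.~Cie\'sla.
\newblock Scaling properties of the number of random sequential adsorption iterations needed to generate saturated random packing.
\newblock {\em J. Stat. Phys.}, 166:39--44, 2017.

\bibitem{Evans}
J.~W. Evans.
\newblock Random and cooperative sequential adsorption.
\newblock {\em Rev. Mod. Phys.}, 65:1281--1329, 1993.

\bibitem{Feder}
J.~Feder.
\newblock Random sequential adsorption.
\newblock {\em J. Theor. Biol.}, 87:237--254, 1980.

\bibitem{LP}
G.~Last and M.~Penrose.
\newblock {\em Lectures on the Poisson Process}.
\newblock Cambridge University Press, Cambridge, 2018.

\bibitem{Penrose}
M.~D. Penrose.
\newblock Random parking, sequential adsorption, and the jamming limit.
\newblock {\em Comm. Math. Phys.}, 218:153--176, 2001.

\bibitem{PY}
M.~D. Penrose and J.~E. Yukich.
\newblock Limit theory for random sequential packing and deposition.
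\newblock {\em Ann. Appl. Probab.}, 12:272--301, 2002.

\bibitem{Pomeau}
Y.~Pomeau.
\newblock Some asymptotic estimates in the random parking problem.
\newblock {\em J. Phys. A}, 13:L193--L196, 1980.

\bibitem{Renyi}
A.~R\'enyi.
\newblock On a one-dimensional problem concerning random space filling.
\newblock {\em Publ. Math. Inst. Hung. Acad. Sci.}, 3:109--127, 1958.

\bibitem{Resnick}
S.~I. Resnick.
\newblock {\em Extreme Values, Regular Variation, and Point Processes}.
\newblock Springer, New York, 1987.

\bibitem{SW}
R.~Schneider and W.~Weil.
\newblock {\em Stochastic and Integral Geometry}.
\newblock Springer, Berlin, 2008.

\bibitem{SPY}
T.~Schreiber, M.~D. Penrose, and J.~E. Yukich.
\newblock Gaussian limits for multidimensional random sequential packing at saturation.
\newblock {\em Comm. Math. Phys.}, 272:167--183, 2007.

\bibitem{Swendsen}
R.~H. Swendsen.
\newblock Dynamics of random sequential adsorption.
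\newblock {\em Phys. Rev. A}, 24:504--508, 1981.

\bibitem{Sznitman}
A.-S. Sznitman.
\newblock On the spectral gap in the Kac--Luttinger model and Bose--Einstein condensation.
\newblock {\em Stochastic Process. Appl.}, 166, 2023. arXiv:2203.08123.

\bibitem{TTVV}
J.~Talbot, G.~Tarjus, P.~R. Van~Tassel, and P.~Viot.
\newblock From car parking to protein adsorption: an overview of sequential adsorption processes.
\newblock {\em Colloids Surf. A}, 165:287--324, 2000.

\bibitem{ZT}
G.~Zhang and S.~Torquato.
\newblock Precise algorithm to generate random sequential addition of hard hyperspheres at saturation.
\newblock {\em Phys. Rev. E}, 88:053312, 2013.

\end{thebibliography}

\end{document}
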